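# Profile maximum likelihood at the cube-root scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute an exp(−O(n^{1/3}))-approximate profile maximum likelihood (PML) distribution in polynomial time. The best previous guarantee was exp(−O(√n log n)). The method replaces the unknown probabilities by a Poisson process and applies James's partition calculus. The marginal likelihood gives a convex relaxation, and the posterior rounds it. We also prove that the minimax redundancy of patterns is Θ(n^{1/3}), removing the remaining logarithmic gap, and we determine the order of the error amplification of PML.

## 1. Problems and results

Draw n independent samples from a discrete distribution p. Their *profile* φ is the multiset of nonzero symbol counts. Let Φ_n be the set of profiles and P_p the law of φ. A distribution q in a class 𝒫 is a *β-approximate PML over 𝒫* if
$$P_q(\varphi)\ge\beta\sup_{p\in\mathcal P}P_p(\varphi).$$
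Let 𝒫_K be the class of distributions with at most K atoms, where K=∞ is allowed. Throughout, n≥2,
$$r=n^{1/3},$$
and C, c denote positive absolute constants that may change from line to line.

### Computing the PML

PML was introduced by Orlitsky, Santhanam, Viswanathan and Zhang [1]. Acharya, Das, Orlitsky and Suresh [2] showed that it gives a universal estimator of symmetric properties, and asked for efficient approximations.

Charikar, Shiragur and Sidford [3] achieved β=exp(−O(n^{2/3}log n)). Anari, Charikar, Shiragur and Sidford achieved exp(−O(√n log n)) [4], and exp(−O(d log n)) for profiles with d distinct counts [5]. Since d can be of order √n, the worst-case bound is unchanged. Charikar, Jiang, Shiragur and Sidford [6] reached the exponent Õ(n^{1/3}) for a weaker problem, in which the competitor p must come from a prescribed coarse grid. We compete with every p and lose no logarithm.

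**Theorem 1.** There is a deterministic algorithm that, given φ∈Φ_n and K≤∞, computes an e^{−Cr}-approximate PML over 𝒫_K in time polynomial in n. For K=∞, a randomized algorithm does so in O(n^{5/3}log² n) operations, with failure probability at most e^{−r}.

We count real arithmetic operations, evaluations of elementary functions, and uniform or Poisson draws at unit cost. The output is a list of probabilities with multiplicities.

### Pattern redundancy

The *pattern* of a sample is the partition of {1,…,n} into positions holding equal symbols. Patterns with the same profile are equally likely. Their average and worst-case minimax redundancies are therefore
$$\bar R_n=\inf_Q\sup_p \mathrm{KL}(P_p\|Q)\ \le\ \hat R_n=\log\sum_{\varphi\in\Phi_n}\sup_pP_p(\varphi).$$
Orlitsky, Santhanam and Zhang [7] proved $cr\le\hat R_n\le C\sqrt n$. Acharya, Das and Orlitsky [8] proved $\bar R_n\ge cr$. The best upper bound was O(r(log n)^{4/3}), due to Acharya et al. [9] for $\bar R_n$ and to Tang [10] for $\hat R_n$.

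**Theorem 2.** $\hat R_n\le Cr$. Hence both redundancies are Θ(n^{1/3}).

### Error amplification

Suppose some estimator of a symmetric property fails with probability at most δ. At twice the error, the PML plug-in estimator then fails with probability at most δe^{3√n} [2]. Han and Shiragur [11] improved this to δ^{1−a}exp(C_a n^{1/3+a}) for each a>0. Han [12] showed that the exponent 1/3 cannot be lowered.

**Theorem 3.** Let f map a class 𝒫 into a metric space, and let 0<δ≤1. Suppose that an estimator $\hat f(\varphi)$ satisfies $P_p(d(\hat f,f(p))>\varepsilon)\le\delta$ for all p∈𝒫. Then every β-approximate PML $\hat p$ over 𝒫 satisfies, for all p∈𝒫,
$$P_p\big(d(f(\hat p),f(p))>2\varepsilon\big)\le\frac{\delta}{\beta}\exp\Big(Cr+C\sqrt{r\log(1/\delta)}\Big).$$
Conversely, for all large n there are a class and a symmetric property with δ≤e^{−cr} for which exact PML fails with probability at least c.

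The upper bound is at most β^{−1}δ^{1−a}e^{Cr/a} for every a∈(0,1). The output of Theorem 1 obeys the same bound as exact PML, up to the value of C.

Sections 2–4 prove Theorem 1. Sections 5 and 6 prove Theorems 2 and 3 by a separate argument.

### Poisson probabilities

Write ψ(m,x)=e^{−x}x^m/m!. The inequality log z≤z−1, applied at z=√(x/m), gives
$$\psi(m,x)\le\psi(m,m)\,e^{-(\sqrt x-\sqrt m)^2}.\tag{1}$$
Let I_t=[t²,(t+1)²) for integers t≥0. We use the following fact.

**(★)** If m∉I_t, then ψ(m,·) is monotone on I_t. If m∈I_t, it varies on I_t by a factor of at most e⁹.

Indeed, ψ(m,·) is unimodal with mode m. For m∈I_t and t≥1, its logarithmic derivative has size at most (2t+1)/t² on an interval of length 2t+1. The case t=m=0 is immediate.

## 2. The Poisson relaxation

First, n² symbols suffice up to a factor of 2:
$$\sup_{\mathcal P_\infty}P_p(\varphi)\le2\max_{\mathcal P_{n^2}}P_q(\varphi).\tag{2}$$
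To see this, hash the symbols of p independently and uniformly into n² buckets, giving a random distribution q. Any sample keeps its profile with probability at least 1/2, so E P_q(φ)≥P_p(φ)/2.

Fix φ. We treat two settings together.

* **Free setting** (K=∞). Let m_1,…,m_k be the nonzero counts, and put s(x)=1−e^{−x}.
* **Bounded setting** (K≤n²). We may assume that φ has at most K parts. Pad the counts with zeros so that k=K, and put s(x)=1.

For a finite list λ of nonnegative numbers, define
$$F(\lambda)=\sum_{i_1,\dots,i_k\text{ distinct}}\ \prod_{j=1}^k\psi(m_j,\lambda_{i_j})\prod_{i\notin\{i_1,\dots,i_k\}}(1-s(\lambda_i)),\qquad F^*=\sup_\lambda F(\lambda).$$
In the bounded setting, F vanishes unless λ has K entries, and then it is the permanent of (ψ(m_j,λ_i)).

If F(λ)>0 and T=Σλ_i, then
$$F(\lambda)=c_\varphi\,\psi(n,T)\,P_{\lambda/T}(\varphi),$$
where c_φ is the product of the factorials of the multiplicities in (m_j). The factor ψ(n,T) is largest at T=n. This has two consequences.

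* If F(λ)≥βF\*, then λ/T is a β-approximate PML.
* By (2), some list λ\* with at most n² entries and sum n has F(λ\*)≥F\*/2.

We now replace λ by a Poisson process Π on [0,∞) with finite intensity ν. Points are counted with multiplicity. Put
$$f_\nu(m)=\int\psi(m,x)\,\nu(dx),\qquad G(\nu)=e^{-\int s\,d\nu}\prod_{j=1}^kf_\nu(m_j).$$
The next lemma applies the key idea of James [13, Lemmas 2.1 and 2.2], which combines Palm disintegration with exponential tilting.

**Lemma 4.** Suppose G(ν)>0. Let Π\* be the union of a Poisson process of intensity (1−s)ν and points X_1,…,X_k, all independent, where X_j has law ψ(m_j,x)ν(dx)/f_ν(m_j). Then
$$\mathbb E F(\Pi)=G(\nu),\qquad \Pr\big(F(\Pi^*)\le\tau G(\nu)\big)\le\tau\quad(\tau>0).$$

*Proof.* For h≥0, the multivariate Palm formula gives
$$\mathbb E[h(\Pi)F(\Pi)]=\int\mathbb E\Big[h\Big(\Pi+\sum_j\delta_{x_j}\Big)\prod_{x\in\Pi}(1-s(x))\Big]\prod_j\psi(m_j,x_j)\,\nu(dx_j).$$
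Tilting by the product over Π changes the intensity to (1−s)ν and produces the factor exp(−∫s dν). Thus E[h(Π)F(Π)]=G(ν)E h(Π\*). Take h=1, and then h=1{F≤τG(ν)}. ∎

So G≤F\*, and one posterior draw rounds any ν with almost no loss. It remains to show that sup G is close to F\*.

## 3. The relaxation loses only exp(O(r))

We use Bregman's theorem [14]: a 0–1 matrix with row sums d_j≥1 has permanent at most ∏(d_j!)^{1/d_j}. Applying it to the level sets of real rows is an idea of Soules [15].

**Lemma 5.** Let A be an ℓ×ℓ row-stochastic matrix. Suppose each row is monotone or has all entries at most b/ℓ. Then
$$\operatorname{per}A\le\exp\big(-\ell+(2+2b)\log^2(e\ell)\big).$$

*Proof.* A probability vector a equals $\int_0^{\max a}1_{\{i:\,a_i>v\}}\,dv$. It is therefore the mean of the uniform vector on a random upper level set S, and E(1/|S|)=max a. Choose such sets S_j independently for the rows.

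Put g(d)=log(ed)/d. This function decreases on [1,∞) and is at most 1. Also (d!)^{1/d}/d≤e^{−1+g(d)}. Multilinearity and Bregman's theorem give
$$\operatorname{per}A\le e^{-\ell}\,\mathbb E\Big[1_H\exp\sum_jg(|S_j|)\Big],$$
where H is the event that the sets S_j have distinct representatives.

The sets from decreasing rows are nested initial segments. On H, the t-th smallest of them has size at least t. The same holds for increasing rows. On H, the monotone rows therefore contribute at most $2\sum_{t\le\ell}g(t)\le2\log^2(e\ell)$ to the exponent.

For each remaining row,
$$\mathbb E e^{g(|S_j|)}\le1+2\,\mathbb Eg(|S_j|)\le1+2b\log(e\ell)/\ell.$$
Multiplying these bounds proves the lemma. ∎

The next result compares a permutation mixture pointwise with its i.i.d. counterpart. Comparisons in χ² divergence were developed by Han and Niles-Weed [16], and the quadratic grid is used for a related purpose in [17]. Write ν_λ=Σδ_{λ_i} and f_λ=f_{ν_λ}.

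**Proposition 6.** If λ has K entries with sum n, then for all nonnegative integers m_1,…,m_K,
$$\operatorname{per}\big(\psi(m_j,\lambda_i)\big)\le e^{Cr+C\log^2(eK)}\,e^{-K}\prod_{j=1}^Kf_\lambda(m_j).$$

*Proof.* Sort λ. Let k_t be the number of entries in I_t, and put $f_t(m)=\sum_{\lambda_i\in I_t}\psi(m,\lambda_i)$. Expand the permanent according to the cell t(j) to which each row j is matched. Each term is a product of square permanents, one for each occupied cell.

By (★), Lemma 5 applies with b=e⁹ to each block after its rows are normalized. A block with a zero row contributes zero. Each term is thus at most
$$e^{-K}\exp\Big(C\sum_{t:\,k_t>0}\log^2(ek_t)\Big)\prod_jf_{t(j)}(m_j).$$
Summing the last product over all assignments gives ∏f_λ(m_j).

The cell t=0 contributes at most log²(eK) to the sum in the exponent. For the other cells use log²(ek)≤Ck^{1/4} and Σt²k_t≤n. Hölder's inequality gives
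$$\sum_{1\le t\le r}k_t^{1/4}\le n^{1/4}\Big(\sum_{t\le r}t^{-2/3}\Big)^{3/4}\le Cr,$$
and $\sum_{t>r}k_t^{1/4}\le\sum_{t>r}k_t\le n/r^2=r$. ∎

**Corollary 7.** In both settings, $G(\nu_{\lambda^*})\ge e^{-Cr}F^*$.

*Proof.* In the bounded setting this is Proposition 6. In the free setting, let λ\* have K≤n² entries and pad the counts with K−k zeros. Then F(λ\*) is the permanent divided by (K−k)!. Now use
$$f_{\lambda^*}(0)^{K-k}/(K-k)!\le e^{f_{\lambda^*}(0)},\qquad \int s\,d\nu_{\lambda^*}=K-f_{\lambda^*}(0).\qquad∎$$

**The order r is sharp for this relaxation.** In the free setting take m_j=(10j)² for j≤k, so that k≍r. Put B(x)=Σ_jψ(m_j,x)/ψ(m_j,m_j). By (1), B(x)≤1.1 for x≥1, and B(x)≤e·x·B(1)≤x for x<1. Hence B≤2s. With v_j=f_ν(m_j)/ψ(m_j,m_j), every ν satisfies
$$G(\nu)\le\prod_j\psi(m_j,m_j)\,v_je^{-v_j/2}\le(2/e)^kF(m_1,\dots,m_k).$$

## 4. Proof of Theorem 1

### 4.1 Discretization

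Let η=n^{−1/2} and
$$\mathcal X=\{n^{-2}e^{i\eta}:0\le i\le\lceil3\eta^{-1}\log n\rceil\}\cup\{t^2:t\in\mathbb Z,\ 0\le t\le\sqrt n\}.$$
In the free setting omit the point 0. Then |𝒳|=O(√n log n).

An entry z≥n^{−2} of λ\* can be written as z=x^{1−θ}y^θ, with x and y consecutive points of the geometric grid. Put γ=(1−θ)x+θy−z. Then 0≤γ≤yη²/8≤z/n, and
$$\psi(m,z)=e^\gamma\psi(m,x)^{1-\theta}\psi(m,y)^\theta\le e^\gamma\big[(1-\theta)\psi(m,x)+\theta\psi(m,y)\big].$$
For z<n^{−2}, use ψ(m,z)≤e^γψ(m,n^{−2}) with γ=n^{−2}.

Each γ is at most 1, and their sum is at most 2. We obtain a measure ν′ on 𝒳 with
$$f_{\nu'}\ge f_{\lambda^*},\qquad|\nu'|\le|\nu_{\lambda^*}|+4,\qquad\int x\,d\nu'\le Cn.\tag{3}$$
The integral ∫s dν′ equals |ν′| or |ν′|−f_{ν′}(0). So Corollary 7 gives G(ν′)≥e^{−Cr}F\*.

### 4.2 Optimization

Put a_{xj}=ψ(m_j,x)/s(x). Optimizing the scale of ν gives ∫s dν=k. Writing s(x)ν_x=kw_x, we must maximize
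$$L(w)=\sum_j\log A_j(w),\qquad A_j(w)=\sum_xw_xa_{xj},$$
over probability vectors w on 𝒳. This is a concave mixture likelihood of Kiefer–Wolfowitz type.

Start at the uniform vector and iterate the EM map $w_x^+=w_xk^{-1}\sum_ja_{xj}/A_j(w)$. We recall the convergence argument of Csiszár and Tusnády [18]. A maximizer w\* satisfies $k^{-1}\sum_ja_{xj}/A_j(w^*)=1$ on its support. Jensen's inequality then gives
$$\mathrm{KL}(w^*\|w)-\mathrm{KL}(w^*\|w^+)=\sum_xw_x^*\log\sum_j\frac{a_{xj}}{kA_j(w^*)}\frac{A_j(w^*)}{A_j(w)}\ge\frac{L(w^*)-L(w)}k.$$
Telescoping shows that the best of the first ⌈k log|𝒳|/r⌉ iterates is within r of the optimum. It yields ν with G(ν)≥e^{−Cr}F\*.

In the free setting k≤n, and there are O(√n) distinct counts. Each iteration costs O(n log n), so the total is O(n^{5/3}log² n). Draw Π\* and normalize it. Lemma 4 with τ=e^{−r} proves the randomized claim.

### 4.3 Deterministic rounding

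By (2), it suffices to treat the bounded setting. We truncate the kernel and then take quantiles of the posterior intensity.

**Truncation.** Let u(y)=min(y^{3/2}/√r, y), and call u(√x) the *coordinate* of x. Say that x and m are *near* if their coordinates differ by at most 2. Let ψ°(m,x) equal ψ(m,x) for near pairs and 0 otherwise. Define f° and G° using ψ°.

Suppose x=y² and m are not near, and put d=|√m−y|. Since u′(z)≤(3/2)√(z/r), we have d²(y+d)>r. Hence d²y>r/2 or d³>r/2, and so
$$e^{-d^2/2}\le C(x/r^2+n^{-2}).$$
The function u is 3/2-Lipschitz, so m is near ⌊√m⌋². Together with (1) and (★), this gives, for all x and all m≤n,
$$\psi(m,x)\le\psi^\circ(m,x)+C\Big(\frac x{r^2}+\frac1{n^2}\Big)\sum_{0\le t\le\sqrt n}e^{-(|t-\sqrt x|-1)_+^2/2}\,\psi^\circ(m,t^2).$$
Integrate against ν′. By (3), adding mass at most Cr to ν′ makes its truncated mixture dominate f_{ν′} on {0,…,n}. Thus max G°≥e^{−Cr}F\*. Section 4.2, run with ψ°, computes ν with |ν|=K and G°(ν)≥e^{−Cr}F\*.

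**Quantiles.** Put
$$\pi_{xj}=\nu_x\psi^\circ(m_j,x)/f^\circ_\nu(m_j),\qquad\omega_x=\sum_j\pi_{xj}.$$
The measure ω has mass K. Cut it from left to right into K pieces of unit mass, splitting atoms when necessary. Let θ_{ix} be the mass of piece i at x. Let λ_i be the largest point of piece i. The algorithm outputs λ, normalized.

*Each piece has coordinate range at most 8.* Suppose a piece has extreme coordinates a and b with b−a>8. The ω-mass strictly between them is less than 1. No count has its coordinate in (a+2,b−2), since its whole unit mass would lie strictly between a and b. Every count therefore sends all its mass to coordinates ≤a+4, or all of it to coordinates ≥b−4. The mass at coordinates ≤a+4 is then an integer, so no piece crosses that level. This is a contradiction.

**Likelihood of the output.** For a nonnegative K×K matrix A and a doubly stochastic B, the scaled Sinkhorn bound [4, Section 2] states that
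$$\log\operatorname{per}A\ge-K+\sum_{i,j}B_{ij}\log(A_{ij}/B_{ij}).$$
Take A_{ij}=ψ(m_j,λ_i) and $B_{ij}=\sum_x\theta_{ix}\pi_{xj}/\omega_x$, which is doubly stochastic. Omitting terms of zero weight, define
$$E_i=\sum_{x,j}\theta_{ix}\frac{\pi_{xj}}{\omega_x}\log\frac{\psi(m_j,x)}{\psi(m_j,\lambda_i)}.$$
Concavity of entropy gives
$$\log F(\lambda)\ge-K+\sum_{x,j}\pi_{xj}\log\frac{\psi(m_j,x)\omega_x}{\pi_{xj}}-\sum_iE_i=\log G^\circ(\nu)+\sum_x\omega_x\log\frac{\omega_x}{\nu_x}-\sum_iE_i.$$
The middle sum is nonnegative because |ω|=|ν|. It remains to prove ΣE_i≤Cr.

If λ_i=0, then E_i=0. Otherwise put y_i=√λ_i, and let z_i be the square root of the smallest point of piece i. For x in that piece,
$$\log\frac{\psi(m,x)}{\psi(m,\lambda_i)}\le\frac{(\lambda_i-x)(\lambda_i-m)}{\lambda_i}\le4(y_i-z_i)(y_i-\sqrt m)_+.$$
If B_{ij}>0, then u(y_i)−u(√m_j)≤10. Since u(y)/y is nondecreasing, u(y)−u(z)≥(y−z)u(y)/y for z≤y. Therefore
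$$E_i\le40(y_i-z_i)\max\big(1,\sqrt{r/y_i}\big).$$

The intervals [z_i,y_i] have disjoint interiors. So the pieces with y_i≤11r contribute at most $40\int_0^{11r}\max(1,\sqrt{r/y})\,dy=480r$.

If y_i>11r, then y_i−z_i≤8 and E_i≤320. Moreover, B_{ij}>0 forces m_j≥r². There are at most r such counts, and hence at most r such pieces, because B is doubly stochastic. This proves Theorem 1. ∎

## 5. Profile laws lie near a space of small dimension

**Proposition 8.** For each D≥r there is a linear space $V_D\subset\mathbb R^{\Phi_n}$ with log dim V_D≤C√(rD) such that every P_p is within ℓ¹-distance e^{−D} of V_D.

*Proof.* By approximation, assume p has finite support. Put λ=np, and let μ be the law of the profile of independent Poisson(λ_i) counts. Its restriction to Φ_n is ψ(n,n)P_p, and ψ(n,n)≥1/(e√n).

We work in the Banach algebra ℓ¹ of signed measures on all profiles, where multiplication is convolution under multiset union.

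**Step 1: types.** Let J_t=[t⁴/r²,(t+1)⁴/r²) for t≥0. For t≥1, let k_t count the entries of λ in J_t. Then
$$\sum_{t\ge1}k_tt^4\le r^5.\tag{4}$$
In particular, at most Cr cells are occupied.

Split each occupied J_t with t≥1 into k_t equal intervals. Let y_t be the left endpoint of the interval containing the mean of the entries in J_t. Let T_0 be the sum of the entries in J_0. The *type* of λ consists of ⌊T_0⌋ and all the k_t and y_t. By (4), the number of types is at most
$$(n+1)e^r\prod_{t\ge1}\sum_{k\ge0}(k+1)e^{-k(t/r)^4}=(n+1)e^r\prod_{t\ge1}\big(1-e^{-(t/r)^4}\big)^{-2}\le e^{Cr}.$$
The last step compares the logarithm with a convergent integral.

Fix a type, and let par(d) be the number of integer partitions of d. We will factor μ into S≤Cr elements, each of the form $\sum_{d\ge0}\xi_d$. Here ξ_d will lie in a space of dimension at most par(d) that depends only on the type and the factor. Call $\sum_de^d\|\xi_d\|_1$ the *weight* of the factor.

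**Step 2: an occupied cell with t≥1.** Write k=k_t, y=y_t and a_i=(λ_i−y)/√y for its entries. The a_i lie in an interval of length ε=15t/r, and their mean satisfies |ā|≤ε/k.

Let h_d be the orthonormal Charlier polynomials for Poisson(y). Their generating function is
$$\frac{\psi(m,\lambda_i)}{\psi(m,y)}=\sum_{d\ge0}\frac{a_i^d}{\sqrt{d!}}h_d(m).$$
Permuting the counts does not change their profile. For a uniform permutation σ, the permuted counts have density $\sum_dL_d$ with respect to Poisson(y)^{⊗k}, where
$$L_d=\sum_{|\alpha|=d}\mathbb E_\sigma\Big[\prod_ja_{\sigma(j)}^{\alpha_j}\Big]\prod_j\frac{h_{\alpha_j}(m_j)}{\sqrt{\alpha_j!}}.$$
The coefficient depends only on the partition underlying α. So L_d lies in a fixed space of dimension at most par(d). Orthogonality and the multinomial theorem give
$$\|L_d\|_2^2=\mathbb EZ^d/d!,\qquad Z=\sum_ia_ia_{\sigma(i)}.$$

We have EZ=kā²≤1+kε⁴. A transposition changes Z by at most ε². Applying the Azuma–Hoeffding bound to the martingale that reveals σ gives
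$$\sum_d(2e^2)^d\|L_d\|_2^2=\mathbb Ee^{2e^2Z}\le e^{C(1+k\varepsilon^4)}.$$
Let ξ_d be the image of L_d·Poisson(y)^{⊗k} under the profile map. Then ‖ξ_d‖₁≤‖L_d‖₂. By Cauchy–Schwarz, this factor has weight at most exp(C(1+kε⁴)). By (4), these weights have product at most e^{Cr}.

**Step 3: the cell J_0.** Let z_m be the point mass at the profile {m}, with z_0=1. One symbol of rate x has profile law
$$e^{-x}\sum_m\frac{x^mz_m}{m!}=e^{x(z_1-1)}\Big(1+\sum_{d\ge2}x^dv_d\Big).$$
Here v_d is the coefficient of x^d in $e^{-xz_1}\sum_mx^mz_m/m!$. The linear coefficient vanishes, and ‖v_d‖₁≤2^d/d!.

The cell therefore contributes two factors. The first is
$$e^{T_0(z_1-1)}=\sum_d\frac{(T_0-\lfloor T_0\rfloor)^d}{d!}\,e^{\lfloor T_0\rfloor(z_1-1)}(z_1-1)^d.$$
It needs one dimension in each degree. Its weight is at most e^{2e}, because $e^{\lfloor T_0\rfloor(z_1-1)}$ is a probability measure.

The second is $\prod_{\lambda_i\in J_0}(1+\sum_{d\ge2}\lambda_i^dv_d)$. Its part of degree d in λ lies in the span of the products $\prod_jv_{\kappa_j}$ over partitions κ of d with parts at least 2. Its weight is at most
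$$\exp\Big(C\sum_{\lambda_i\in J_0}\lambda_i^2\Big)\le e^{Cn/r^2}=e^{Cr}.$$

**Step 4: truncation.** Multiply the factors and keep the terms of total degree at most N. The ℓ¹ error is at most e^{Cr−N}. For every b>0, the retained part lies in a fixed space of dimension at most
$$\sum_{d_1+\dots+d_S\le N}\prod_i\operatorname{par}(d_i)\le e^{bN}\prod_{j\ge1}(1-e^{-bj})^{-S}\le\exp\Big(bN+\frac{\pi^2S}{6b}\Big).$$
Take b=√(r/N) and N=⌈D+C′r⌉, with C′ a sufficiently large constant. Restrict to Φ_n, divide by ψ(n,n), and add the spaces over all e^{Cr} types. ∎

## 6. Proofs of Theorems 2 and 3

We need a standard consequence of Auerbach's maximal-determinant argument. Suppose a family 𝓕 of vectors spans a space of dimension d, and each member has ℓ¹ norm at most δ. Then
$$\sum_\varphi\sup_{g\in\mathcal F}|g(\varphi)|\le d\delta.\tag{5}$$
Indeed, choose g_1,…,g_d in the closure of 𝓕 with maximal absolute determinant. By Cramer's rule, every g∈𝓕 is a combination of them with coefficients in [−1,1].

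**Proposition 9.** Let A⊂Φ_n and 0<δ≤1. Suppose P_q(A)≤δ for every q in a class 𝒬. Then
$$\sum_{\varphi\in A}\sup_{q\in\mathcal Q}P_q(\varphi)\le\delta\exp\Big(Cr+C\sqrt{r\log(1/\delta)}\Big).$$

*Proof.* Put D=max(r, log(1/δ)). Choose $g_{q,i}\in V_{D+i}$ within distance e^{−D−i} of P_q. Then
$$P_q=g_{q,0}+\sum_{i\ge0}(g_{q,i+1}-g_{q,i}).$$
Restricted to A, the first term has norm at most 2δ. The i-th difference has norm at most 2δe^{−i}. It lies in $V_{D+i}+V_{D+i+1}$, which has dimension at most
$$2\exp\big(C\sqrt{r(D+i+1)}\big)\le\exp\big(C'\sqrt{rD}+i/2\big).$$
Apply (5) to each term and sum over i. ∎

**Proof of Theorem 2.** Take A=Φ_n and δ=1 in Proposition 9. The matching lower bound is that of [8]. ∎

**Proof of Theorem 3, upper bound.** Fix p, and set
$$A=\{\varphi:d(\hat f(\varphi),f(p))\le\varepsilon\},\qquad\mathcal Q=\{q\in\mathcal P:d(f(q),f(p))>2\varepsilon\}.$$
By the triangle inequality, P_q(A)≤δ for every q∈𝒬. Hence
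$$P_p(\hat p\in\mathcal Q)\le\delta+\beta^{-1}\sum_{\varphi\in A}\sup_{q\in\mathcal Q}P_q(\varphi).$$
Now apply Proposition 9. ∎

**Proof of Theorem 3, converse.** Let k=⌊κr⌋ for a small constant κ, and let p_i be proportional to k+i for 1≤i≤k. Then 1/(2k)≤p_i≤2/k. Let N be the vector of sample counts, put q=N/n, and write M_p for the multinomial law of N. By (1),
$$\log\frac{M_q(N)}{M_p(N)}\ge\sum_i\big(\sqrt{N_i}-\sqrt{np_i}\big)^2.$$
Each difference on the right converges in law to a centred normal variable of variance 1/4, uniformly in i. For large n, each summand truncated at 1 thus has mean at least 2c_0, where c_0>0 is absolute. The sum is therefore at least c_0k with probability at least c_0.

Let σ_i be the rank of N_i, with ties broken by index. We have Var(N_i−N_j)≤4n/k and |E(N_i−N_j)|≥n|i−j|/(2k²). Chebyshev's inequality gives
$$\mathbb E|\sigma_i-i|\le\sum_{j\ne i}\frac{16\kappa^3}{(i-j)^2}.$$
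The entropy of an integer-valued variable tends to zero with its mean absolute value. Since φ and σ determine N, we can fix κ so small that
$$\mathbb E\log\frac{P_p(\varphi)}{M_p(N)}=H(N\mid\varphi)\le\sum_iH(\sigma_i-i)\le c_0^2k/4.$$
The logarithm is nonnegative, so it exceeds c_0k/2 with probability at most c_0/2. Also P_q(φ)≥M_q(N). Consequently, with probability at least c_0/2,
$$P_q(\varphi)\ge e^{c_0k/2}P_p(\varphi).\tag{6}$$

Define γ by (1−γ)^n=e^{−c_0k/4}. For any distribution q on {1,…,k}, let $\tilde q$ be (1−γ)q together with mass γ spread uniformly over ⌈n²e^n⌉ new symbols. Let 𝒫 consist of p and all the $\tilde q$. Let f indicate that the support has more than k points, and take ε=1/3.

Estimate f by 1 if some count equals 1, and by 0 otherwise. The error probability is at most e^{−c_0k/4}+e^{−n} under each $\tilde q$. Under p it is at most kn(1−1/(2k))^{n−1}. Both bounds are at most e^{−cr} for large n.

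On the event (6), however, $P_{\tilde q}(\varphi)\ge(1-\gamma)^nP_q(\varphi)>P_p(\varphi)$. So under p, exact PML gives the wrong value of f with probability at least c_0/2. ∎

## 7. What remains open

The orders in Corollary 7 and Theorem 2 are sharp. So is the threshold log(1/δ)≍n^{1/3} in Theorem 3, over general classes. We have not determined the leading constants. We also do not know whether an exp(−o(n^{1/3}))-approximate PML can be computed in polynomial time. The example in Section 3 shows only that the value of our relaxation cannot certify one.
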